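\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diver}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The sharp exponent in Rickman's Picard theorem}
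\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C65; Secondary 57M12, 30D35.}
\keywords{Quasiregular maps, Rickman's Picard theorem, Omitted values, Branched covers, Lakes of Wada}

\begin{abstract}
We determine the growth exponent of the constant in Rickman's Picard theorem. In every dimension $n\ge3$, the largest number of points omitted by a non-constant entire $K$-quasiregular map is $K^{n-1+o(1)}$ as $K\to\infty$. More precisely, the number of omitted points is at most $C(n)(K_OK_I)^{(n-1)/n}$, and this exponent is optimal for all compatible bounds on the outer and inner dilatations. The examples come from a new method of constructing quasiregular maps from flows on graphs. It also gives an independent proof that every finite set can be omitted.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $K\ge1$. A continuous map $f\in W^{1,n}_{\rm loc}(\R^n,\S^n)$ is \emph{$K$-quasiregular} if
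\[
 |Df(x)|^n\le KJ_f(x)
\]
for almost every $x$. The least such $K$ is the \emph{outer dilatation} $K_O(f)$. The \emph{inner dilatation} $K_I(f)$ is the least $K$ for which $J_f\le K\,l(Df)^n$ almost everywhere, where $l(\cdot)$ denotes the smallest singular value. One always has $K_I\le K_O^{n-1}$ and $K_O\le K_I^{n-1}$. We refer to \cite{RiBook} for the general theory.

The value distribution theory of these maps rests on the following two results. The first is due to Rickman \cite{Ri80}. The second is due to Rickman \cite{Ri85} for $n=3$, and to Drasin and Pankka \cite{DP} in general.

\begin{thm}[Rickman; Drasin--Pankka]\label{thm:old}
Let $q(n,K)$ be the supremum of $\#(\S^n\setminus f(\R^n))$ over all non-constant $K$-quasiregular maps $f\colon\R^n\to\S^n$.
\begin{enumerate}[label=(\roman*)]
\item The number $q(n,K)$ is finite.
\item If $n\ge3$, then $q(n,K)\to\infty$ as $K\to\infty$.
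\end{enumerate}
\end{thm}

Part (i) has potential-theoretic proofs by Eremenko and Lewis \cite{EL}, Lewis \cite{Le}, and Bonk and Poggi-Corradini \cite{BP}. The method of \cite{BP} was extended to quasiregular values by Kangasniemi and Onninen \cite{KO}, and recently to a Great Picard theorem by Kangasniemi and Zhu \cite{KZ}.

Picard's theorem says that $q(2,K)=2$. For $n\ge3$, Theorem \ref{thm:old} leaves open how many points can actually be omitted. The argument of \cite{BP} gives $q(n,K)\le C(n)K^{n(n-1)}$, as is computed in \cite[Section 4]{KZ}. We know of no earlier lower bound with an explicit rate.

In this paper we find the correct exponent. Let $q(n;K_1,K_2)$ be the largest number of points omitted by a non-constant quasiregular map $f\colon\R^n\to\S^n$ with $K_O(f)\le K_1$ and $K_I(f)\le K_2$. Nothing is lost by assuming that
\begin{equation}\label{eq:compatible}
 1\le K_1\le K_2^{n-1}\qquad\text{and}\qquad 1\le K_2\le K_1^{n-1}.
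\end{equation}

\begin{thm}\label{thm:main}
Let $n\ge3$ and $\eps>0$. If $K_1$ and $K_2$ satisfy \eqref{eq:compatible}, then
\[
 c(n,\eps)\,(K_1K_2)^{\frac{n-1}{n}-\eps}\le q(n;K_1,K_2)\le C(n)\,(K_1K_2)^{\frac{n-1}{n}},
\]
where $c(n,\eps)>0$.
\end{thm}

This gives the growth exponent of Rickman's constant under each of the usual conventions.

\begin{cor}\label{cor:main}
For every $n\ge3$,
\[
 \lim_{K\to\infty}\frac{\log q(n,K)}{\log K}=n-1.
\]
The limit is also $n-1$ if the condition $K_O\le K$ is replaced by $K_I\le K$. It is $2(n-1)/n$ if the condition is replaced by $\max(K_O,K_I)\le K$.
\end{cor}

The lower bound applies equally to the constants in the Little and Great Picard theorems for quasiregular values; see Remark \ref{rem:values}. We do not know whether the $\eps$ in Theorem \ref{thm:main} can be removed.

\subsection{The main ideas of the proof}

The upper bound is a short refinement of \cite{BP}. One of the $q$ regions where $f$ is near an omitted point must be narrow. We use this twice, once against each dilatation. The proof suggests what an extremal map should look like: at every scale, these regions should contain $q$ interlaced tubes of aspect ratio $R=q^{1/(n-1)}$, and $K_OK_I$ should be about $R^n$. Building such a map takes up most of the paper, and has three parts.

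\subsubsection{From flows to maps}
The sphere with $q$ punctures is a thickening of a tree $T$ with $q$ ends. We show that a graph spread through $\R^n$, with a height function into $T$ and a balanced integer flow, can be realized by a quasiregular map. We first take a piecewise linear map which follows the height function and is allowed to fold. We then insert sheets along the flow, and cancel each fold against one of them. The distortion depends on the size of the flow, but not on $q$.

\subsubsection{Conductors}
A tube of aspect ratio $R$ has to carry about $R$ units of flow, while the height changes by only one unit along its whole length. We build a graph which does this at a cost of about $R\cdot R^{n-1}$ in the product $K_OK_I$.

\subsubsection{Lakes of Wada}
Finally, we arrange almost $R^{n-1}$ disjoint systems of such tubes at all scales at once, by coding their positions with digits. At the small scales we merge the systems one at a time, so that no more than three ever meet.

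Several ingredients have older roots. Lakes of Wada underlie the constructions in \cite{Ri85,DP}; see also \cite{PW2}. Deforming branched covers by moving simple covers is an idea of Rickman \cite{Ri85}, developed in all dimensions by Pankka and Wu \cite{PW}. Replacing a negatively oriented simplex by the complement of its image goes back to Alexander \cite{Al}, and reserving marker digits is a standard device from synchronizing codes \cite{Gi}. Our construction does not rely on results from these works. It uses only elementary piecewise linear (PL) topology, as found in \cite{RS}.

\subsection{The structure of this paper}
Section \ref{sec:prelim} contains conventions and the basic facts on simple covers. The upper bound is proved in Section \ref{sec:upper}. Section \ref{sec:packets} provides quantitative deformations in dimension $n-1$. Sections \ref{sec:networks}, \ref{sec:conductors} and \ref{sec:wada} carry out the three steps above, and Section \ref{sec:final} combines them.

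\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $n\ge3$, $m=n-1$, and $I=[-1,1]^m$. The cube $c+rI$ is said to have radius $r$. We let $\beta\ge3$ be an odd integer, to be chosen in Section \ref{sec:wada}, and we put $B=\beta^m$.

In Section \ref{sec:upper}, implicit constants depend only on $n$. Elsewhere, constants $C$, the symbol $\lesssim$, and the word ``bounded'' allow dependence on $n$, on the parameters $\beta,\Theta,\Lambda$, and on the constants in the hypotheses. They never allow dependence on the large parameters $q$, $\kappa$ and $\ell$. Given $\kappa\ge1$, we write
\[
 X\lessapprox Y\qquad\text{if}\qquad X\le C\log^C(2+\kappa)\,Y .
\]
A PL map between oriented manifolds of the same dimension is \emph{positive} if its Jacobian is positive on every top-dimensional simplex. It is then a local homeomorphism outside the skeleton of codimension two.

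\subsection{Constructions of finite type}\label{sec:finite}
A \emph{size function} is a $1$-Lipschitz function $\rho\colon\R^n\to(0,\infty)$. It defines a length metric $d$ with length element $|dx|/\rho(x)$. It also defines a Whitney triangulation of $\R^n$, by simplices of size comparable to $\rho$ and of finitely many shapes.

A PL configuration over $\R^n$ is of \emph{finite type} if its restrictions to subcomplexes of any given $d$-diameter belong to a finite list depending only on the constants. Here we identify restrictions which differ by a similarity of $\R^n$, or by rescaling and translating the target.

Suppose that a PL construction consists of choices made in sets of bounded diameter and bounded overlap. Applied to data of finite type, it can be arranged to give an output of finite type. To see this, divide the sets into boundedly many classes of widely separated sets, treat the classes in turn, and make the same choice in equal local situations. We always proceed in this way. In particular, the non-degenerate affine maps that occur are uniformly bilipschitz after rescaling.

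\subsection{Simple covers}\label{sec:simple}
Let $\Sigma$ be the $m$-sphere obtained by doubling $I$. We identify $I$ with its front half. The inclusion $I\to\Sigma$ extends to a positive piecewise isometry $\wp\colon\R^m\to\Sigma$, by repeatedly reflecting in the faces of $I$ and exchanging the two halves of $\Sigma$. Since $\beta$ is odd, the formula
\[
 L(\wp(x))=\wp(\beta x)
\]
defines a Latt\`es map $L\colon\Sigma\to\Sigma$. It is a positive piecewise similarity of ratio $\beta$ and degree $B$.

Let $\phi\colon X\to\Sigma$ be a positive map of a connected $m$-manifold. Take an unknotted $(m-1)$-disc in a ball on which $\phi$ is an embedding. Cut $X$ along the disc, cut a copy of $\Sigma$ along its image, and glue the two crosswise. The cut sphere is a ball, so the result can be identified with $X$ by a PL homeomorphism which is the identity outside the given ball. We obtain a new positive map on $X$, and say that we have \emph{inserted a simple cover}.

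The disc can be moved by an isotopy within the connected set where $\phi$ is a local homeomorphism. By isotopy extension and the Alexander trick, any two insertions are therefore joined by a family $\phi_\tau$, fixed on $\partial X$, for which $(x,\tau)\mapsto(\phi_\tau(x),\tau)$ is positive. We call this \emph{sliding}. The Alexander trick is also valid for bilipschitz maps, so we may allow bilipschitz identifications with $X$. The family is then Lipschitz, with $l(D\phi_\tau)$ bounded from below.

\begin{lem}\label{lem:lattes}
Let $\psi\colon I\to\Sigma$ be the map $x/(4\beta)$ with one simple cover inserted. By sliding, $L\circ\psi$ can be deformed to the map $x/4$ with $B$ simple covers inserted in prescribed disjoint balls.
\end{lem}

\begin{proof}
After scaling by $\beta$, the map $L$ is a composition of $m$ maps, each of which folds the double of a box $[-\beta,\beta]\times E$ onto the double of $[-1,1]\times E$. The double of an outermost slab of width $2$ is mapped homeomorphically onto the target cut along an end face. It is thus a simple cover. Removing such slabs one at a time, we see that each folding is the identity with $\beta-1$ simple covers successively inserted away from $I/4$. Post-composition with it turns each simple cover into one which carries $\beta-1$ further ones. We slide these off, the last inserted first, and continue with the next folding.
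\end{proof}

\section{The upper bound}\label{sec:upper}

\begin{prop}\label{prop:upper}
If a non-constant quasiregular map $f\colon\R^n\to\S^n$ omits $q$ points, then $q^{n/m}\lesssim K_O(f)K_I(f)$.
\end{prop}

\begin{proof}
We may assume that $q$ is large. Let $y_1,\dots,y_q$ be omitted, and let $d\mu=J_f\,dx$, with the Jacobian taken in the spherical metric. We use the following facts from \cite[Sections 2--5]{BP}.

First, $\mu(\R^n)=\infty$, and by Rickman's hunting lemma there are balls $\B$ with $A=\mu(\B)$ arbitrarily large and $\mu(8\B)\lesssim A$. Second, there are $C^1$ functions $v_i\colon\S^n\setminus\{y_i\}\to[0,\infty)$, tending to $\infty$ at $y_i$, such that
\[
 u_i=v_i\circ f,\qquad V_i=(\adj Df)\,(|\nabla v_i|^{n-2}\nabla v_i)\circ f
\]
satisfy $\diver V_i=J_f$ weakly. Third, the sets $\{u_i>t\}$ have no bounded components.

Put $e_i=V_i\cdot\nabla u_i=(|\nabla v_i|^n\circ f)J_f$. Since $|\adj Df|=J_f/l(Df)$, we have
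\begin{equation}\label{eq:two}
 |\nabla u_i|^n\le K_Oe_i,\qquad |V_i|\le K_I^{1/n}e_i^{m/n}.
\end{equation}
Fix $M_0$ so that the sets $\{u_i>M_0\}$ are pairwise disjoint. Take a ball $\B$ as above, and rescale it to the unit ball. Choose $i$ with $|\{u_i>M_0\}\cap8\B|\lesssim1/q$, drop the index $i$, and put $X=K_I/q$.

On $\{u\le M_0\}$, the ratio $e/J_f$ is bounded independently of $\B$. Hence, if $0\le\eta\le1$ is supported in $8\B$ and $|\nabla\eta|\lesssim1$, H\"older's inequality gives
\begin{equation}\label{eq:flux}
 \int_F\eta^m|\nabla\eta||V|\lesssim X^{1/n}\Big(\int_F\eta^ne\Big)^{m/n}+o(A)
\end{equation}
as $A\to\infty$, uniformly over measurable sets $F$.

Let $M=\sup_{2\B}u$. First take $\eta$ equal to $1$ on $\B$ and supported in $2\B$, and put $Y=\int\eta^m|\nabla\eta||V|$. Testing $\diver V=J_f$ with $\eta^n$ and with $\eta^nu$ gives $A\le nY$ and $\int\eta^ne\le nMY$. For large $A$, \eqref{eq:flux} therefore yields $Y\lesssim X^{1/n}(MY)^{m/n}$. Thus
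\begin{equation}\label{eq:AM}
 A\lesssim XM^m .
\end{equation}
In particular, we may assume that $M>2M_0$.

Next take $\eta$ equal to $1$ on $4\B$, and put $E=\int_{\{u<M\}}\eta^ne$. Testing with $\eta^n(M-u)^+$ and using \eqref{eq:flux}, we get $E\lesssim MA+MX^{1/n}E^{m/n}$. By \eqref{eq:AM}, $E\lesssim XM^n$, and so \eqref{eq:two} gives
\begin{equation}\label{eq:energy}
 \int_{4\B}|\nabla\min(u,M)|^n\lesssim \frac{K_OK_I}{q}M^n.
\end{equation}

Every sphere $\partial(r\B)$ with $2<r<4$ contains a point where $u\ge M$. For a set of such $r$ of measure at least $1$, the set $\{u>M_0\}$ has area $\lesssim1/q$ in the sphere. Then $\min(u,M)$ oscillates by at least $M/2$ on a cap of radius $\lesssim q^{-1/m}$. Morrey's inequality on the cap gives
\[
 M^n\lesssim q^{-1/m}\int_{\partial(r\B)}|\nabla\min(u,M)|^n
\]
for almost all of these $r$. Integrating in $r$ and comparing with \eqref{eq:energy} proves the claim.
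\end{proof}

\section{Packets and their deformations}\label{sec:packets}

We need maps from a cube into $\Sigma$ which have large degree and are nearly conformal. We also need to deform them into each other. Fix $\kappa\ge1$.

\begin{defn}
Let $\Delta\subset\R^m$ be a cube of radius $r$. A Lipschitz family $\phi_\tau\colon\Delta\to\Sigma$, $0\le\tau\le1$, is \emph{tame} if $\phi_\tau=\wp$ on $\partial\Delta$ and, almost everywhere, $J_{\phi_\tau}>0$ and
\[
 |D\phi_\tau|+r^{-1}|\partial_\tau\phi_\tau|\lessapprox l(D\phi_\tau),\qquad 1\lessapprox l(D\phi_\tau)\lessapprox\kappa^{1/m}.
\]
\end{defn}

Tame families can be run simultaneously on disjoint subcubes, and $\lessapprox1$ of them can be concatenated.

In this section, $|y|$ is the maximum norm on the front half of $\Sigma$, and $|y|=1$ on the back half. Let $\chi$ be $1$ on $[0,1/4]$, zero on $[1/2,1]$, and linear in between. For $0<r\le1/4$ and $|c|\le1/4$, define homeomorphisms of $\Sigma$, equal to the identity on the back half, by
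\[
 R_r(y)=\lambda_r(y)\,y,\qquad \Phi_c(y)=y+\chi(|y|/2)\,c,\qquad H_{c,r}=\Phi_c\circ R_r,
\]
where $\lambda_r(y)=(4r)^{\chi(|y|)}$. Then $H_{c,r}(x/4)=c+rx$ for $x\in I$, and the maps $\Phi_c$ are uniformly bilipschitz. If $\log(1/r)\lessapprox1$, differentiation gives
\begin{equation}\label{eq:R}
 \lambda_r\lessapprox l(DR_r)\le|DR_r|\lessapprox\lambda_r,\qquad
 \Big|\frac{\partial R_r(y)}{\partial\log r}\Big|\lesssim\lambda_r(y)|y|,\qquad |R_r|\le\lambda_r .
\end{equation}

Let $s\colon I\to\Sigma$ be the map $x/4$ with one simple cover inserted. The \emph{packet of level $a\ge0$} on a cube $c+rI\subset(\beta^a/4)I$ is the map
\[
 x\mapsto L^a\circ H_{c/\beta^a,\,r/\beta^a}\circ s\big((x-c)/r\big).
\]
It equals $\wp$ on the boundary of the cube. Its \emph{degree}, meaning the number of preimages of a generic point in excess of those under $\wp$, is $B^a$. By \eqref{eq:R}, it satisfies the bounds required of a tame family when $\beta^a/r\lessapprox\kappa^{1/m}$.

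Let $w\le\beta^a$, and let $\Delta\subset(w/4)I$ have radius $\gtrsim w$. A \emph{load of level $a$ and scale $w$} on $\Delta$ is a map of positive degree $\lesssim\kappa w^m$ which has one of two forms.
\begin{enumerate}[label=(\alph*)]
\item A \emph{sheet load} is a map $x\mapsto L^a\circ R_{w/(4\beta^a)}\circ\psi(x/w)$. Here $\psi$ is the inclusion $w^{-1}\Delta\to\Sigma$ with some simple covers inserted, and it belongs to a fixed finite list.
\item A \emph{packet load} equals $\wp$ outside $\lessapprox1$ disjoint subcubes of radius $\gtrapprox w$, called \emph{blocks}. Each block is divided into $B^j$ congruent cubes, for some $j\ge0$ depending on the block, and each of these carries a packet of level $a$.
\end{enumerate}
By expanding in base $B$, we see that every positive multiple of $B^a$ which is $\lesssim\kappa w^m$ is the degree of a packet load.

\begin{lem}\label{lem:loads}
Suppose that each of two maps on a cube $\Delta$ consists of boundedly many loads on disjoint subcubes, and equals $\wp$ elsewhere. Assume that the levels of all the loads differ by bounded amounts, that $\Delta\subset(w/4)I$ for each of their scales $w$, and that the two total degrees agree. Then the two maps are joined by a tame family.
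\end{lem}

\begin{proof}
We use three moves.

\emph{A sheet load can be turned into packets.} By sliding, we may assume that $\psi$ consists of packets of level $0$ from a fixed finite list. After removing $L^a$ and rescaling, we must deform $H_{c,r}\circ H_{c',r'}\circ s$ to $H_{c+4rc',4rr'}\circ s$, where $c'+r'I\subset I/4$ and $r'\gtrsim1$. First use
\[
 H_{c+4\tau rc',\,r}\circ H_{(1-\tau)c',\,r'}\circ s.
\]
Then use $\Phi_{c+4rc'}\circ R_{rr'/\varrho}\circ R_\varrho\circ s$, with $\log\varrho$ moving linearly from $\log r'$ to $\log(1/4)$. The boundary values stay fixed, and \eqref{eq:R} gives tameness.

\emph{A packet of level $a\ge1$ in $(\beta^{a-1}/4)I$ can be turned into $B$ packets of level $a-1$ on its $B$ congruent subcubes.} After removing $L^{a-1}$ and rescaling, the packet is $L\circ\Phi_{c/\beta}\circ R_{r/\beta}\circ s$. First use
\[
 (\Phi_{\tau c}\circ L\circ\Phi_{(1-\tau)c/\beta})\circ R_{r/\beta}\circ s .
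\]
This is independent of $\tau$ where $|R_{r/\beta}\circ s|\le1/(4\beta)$, and elsewhere $\lambda_{r/\beta}\circ s\gtrsim1$. Hence it is tame. Next use
\[
 \Phi_c\circ R_\varrho\circ L\circ R_{r/(4\beta\varrho)}\circ s,
\]
with $\log\varrho$ moving linearly from $\log(1/4)$ to $\log r$. We have $|L(y)|\le\beta|y|$. By \eqref{eq:R}, the $\tau$-derivative is therefore $\lessapprox$ the product of the two factors $\lambda$, and this family is tame too. It ends at $H_{c,r}\circ(L\circ R_{1/(4\beta)}\circ s)$. The map in parentheses is a fixed map to which Lemma \ref{lem:lattes} applies. We deform it accordingly, and finish with the deformation from the first move.

\emph{Blocks can be moved.} If a block is translated with speed $\lessapprox w$ and rescaled with logarithmic speed $\lessapprox1$, then \eqref{eq:R} gives $|\partial_\tau\phi|\lessapprox w\,l(D\phi)$ on each of its packets. This is a tame family on $\Delta$, as long as the radius of the block stays $\gtrapprox w$.

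By the first two moves, each of the given maps can be deformed into $\lessapprox1$ blocks of packets of the lowest level present. By the third, we may shrink the blocks and then move them one at a time without collisions. Whenever $B$ blocks have the same number of packets, we assemble them into one block. After $\lessapprox1$ steps, the blocks represent the base $B$ expansion of the degree, and we move them to standard positions. The outcome is the same for both maps.
\end{proof}

\section{From flows to quasiregular maps}\label{sec:networks}

\subsection{Networks}
Let $T$ be a complete metric tree without leaves and with $q\ge3$ ends. Assume that its branch points are trivalent and at integer distances from each other. One of them is the root $o$. We say that $t$ is \emph{below} $t'$ if $t\in[o,t']$. The \emph{meet} of a set is the highest point which is below all of its points.

\begin{defn}\label{def:network}
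A \emph{$\kappa$-network over $T$} consists of a size function, with metric $d$, and a graph $\cG$. Each vertex $z$ has a position in $\R^n$, a \emph{height} $h(z)\in T$ and a \emph{scale} $w(z)>0$. Each edge $e$ has an integer \emph{level} $a(e)\ge0$ and a \emph{flux} $\mu(e)$, which is a positive multiple of $B^{a(e)}$. We require the following.
\begin{enumerate}[label=(N\arabic*)]
\item Every point of $\R^n$ is at bounded distance from a vertex. Unit balls contain boundedly many vertices, degrees are bounded, and neighbours are at bounded distance.
\item If $d(z,z')\le D$, then $w(z')+\dist(h(z),h(z'))\le C(D)w(z)$. Moreover, $1\lesssim w(z)\lesssim1+\dist(h(z),b)$ for every branch point $b$.
\item The heights of neighbours $z,z'$ are at distance $\gtrsim w(z)$, and no branch point lies strictly between them. At each vertex $z$, the total flux of the edges in a given direction of $T$ at $h(z)$ is positive and does not depend on the direction.
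\item The levels of the edges $e$ at a vertex $z$ differ by bounded amounts, and satisfy $w(z)\lesssim\beta^{a(e)}$ and $\mu(e)\lesssim\kappa w(z)^m$. If $h(z)$ is a branch point, then $\mu(e)\lesssim1$.
\item For every $D$ and every vertex $z$, there is a path from $z$ which goes up at most $C(D)$ edges, then goes down at most $C(D)$ edges, and ends below the heights of all vertices within distance $D$ of $z$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:realize}
Suppose that there is a $\kappa$-network over a tree with $q$ ends. Then for every $\nu\ge1$, there is a non-constant quasiregular map $f\colon\R^n\to\S^n$ which omits $q$ points and satisfies
\[
 K_O(f)\lessapprox\max(\nu^m,\kappa^{1/m}/\nu),\qquad K_I(f)\lessapprox\max(\nu,\kappa/\nu^m).
\]
\end{prop}

\subsection{The target}
After multiplying the metric of $T$ by a constant, we may assume that its branch points are far apart. Thicken $T$ to an oriented surface $F\supset T$, by replacing the $1$-neighbourhood of each branch point with a square $[-1,1]^2$, and each remaining arc $\alpha$ with $[-1,1]\times\alpha$. Let $N$ be the double of $F\times[-1,1]^{n-2}$. Over $\alpha$, it is the cylinder $\Sigma\times\alpha$.

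The part of $N$ over the $2$-neighbourhood of a branch point is a fixed sphere with three holes. Model it by a ball with two round holes, with its boundary components parametrized by similar copies of one bilipschitz map $\Sigma\to\S^m$. Model the cylinders by round shells, using logarithmic coordinates. Nesting these models shows that $N$ is $C(n)$-quasiconformally equivalent to $\S^n$ minus $q$ points, \emph{whatever the lengths of the cylinders are}.

We also use the flat space $\widetilde N$, obtained from $F\times[-1,1]^{n-2}$ by enlarging each $I\times\alpha$ to $\R^m\times\alpha$. It contains $T$. The maps $\wp\times{\rm id}$ define a positive piecewise isometry $\Pi\colon\widetilde N\to N$.

\subsection{Proof of Proposition \ref{prop:realize}}
We start with some normalizations, which only affect the constants. At a vertex whose height is a branch point, we merge initial parts of the edges in each direction, so that the vertex has degree three. We arrange that $w(z)$ is a power of $\beta$, with $1\le w(z)\le\beta^{a(e)}$ for the edges $e$ at $z$. By rescaling $T$, we make the height change by at least $20w(z)$ along these edges. Finally, we round the heights to small fixed fractions of the scales, keeping branch points fixed. The data $(\cG,h,w)$ are now of finite type, and the convention of Section \ref{sec:finite} applies to all PL choices below.

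\subsubsection*{Step 1: a height function on $\R^n$}
Since $n\ge3$, we may embed $\cG$ in $\R^n$, with the vertices near their positions and with edges of bounded length. Extend $h$ monotonically along the edges, and extend $w$ to $\R^n$ by its value at a nearest vertex. Let $D_0$ be large compared with the constants in (N1) and the lengths of the edges.

Take a triangulation with simplices of diameter at most $1$. At each of its vertices, let $u_0$ be the meet of the heights of the vertices of $\cG$ within distance $D_0+1$, and interpolate linearly. Then $u_0(x)$ is below every vertex height within distance $D_0$ of $x$, and above the meet of those within distance $D_0+2$. Define $u\colon\R^n\to T$ to be $h$ on $\cG$, and $u_0$ outside a thin regular neighbourhood of $\cG$. Along each fibre of the neighbourhood, let $u$ run through the arc of $T$ between its two end values.

Apply (N5) with $D=2D_0+2$ to each vertex $z$, and consider the descending part of the resulting path. At its ends, and at its vertices of branch height, add one edge in each missing direction. Do the same at any new leaf of branch height. This is possible by (N3). We get a tree $\lambda(z)\subset\cG$ of bounded size on which $h$ is injective. These trees have the following property.
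\begin{enumerate}
\item[$(*)$] Every $x\in\R^n$ is joined to some $\lambda(z)$ by a path of bounded length, whose $u$-image lies in the $h$-image of $\lambda(z)$ with its terminal edges removed.
\end{enumerate}
Indeed, go from $x$ to the regular neighbourhood, and along a fibre to an edge. Continue to the upper end $z$ of this edge, and then up the ascending part of the path from (N5). All heights on the way lie between the top and the bottom of the descending part.

\subsubsection*{Step 2: a map with folds}
Enlarge $\cG$ by a separate copy of each $\lambda(z)$, attached to $\cG$ only at its leaves and embedded very close to the original. Consider these copies, and also the tripods formed by the three edges at each original vertex of branch height. Subdivide their terminal edges at the midpoints, and call the parts inside the midpoints \emph{cores}. For a core $\lambda$, let $w_\lambda$ and $a_\lambda$ be the least scale and level on the corresponding tree. If $h(\lambda)$ contains a branch point, put $w_\lambda=1$ and $a_\lambda=0$ instead. By (N2) and (N4), this is a bounded change.

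Fix a small $\delta>0$. We thicken the enlarged graph, using pieces of $\widetilde N$.
\begin{itemize}
\item A vertex $z$ which is not interior to a core becomes a \emph{station} $\delta w(z)I\times[h(z)-\delta w(z),h(z)+\delta w(z)]$.
\item A core $\lambda$ becomes a much thinner neighbourhood of $h(\lambda)$, ending on the stations at its leaves.
\item Every other edge becomes a \emph{tube}. This is a thin sheared box joining a subcube of the bottom of one station to a congruent subcube of the top of another. The subcubes on each face are disjoint.
\end{itemize}
Embed the resulting oriented handlebody as a thin neighbourhood of the enlarged graph. Its tautological map to $\widetilde N$ is positive, and is within $C\delta w$ of $u$. Extend it to a PL map $g\colon\R^n\to\widetilde N$ within $C\delta w$ of $u$, whose simplices have images of diameter $\lesssim\delta w$. By general position, we may assume that $g$ is non-degenerate on every $n$-simplex.

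Next we isolate the simplices $\sigma$ on which $J_g<0$. Let $\sigma^\circ$ be the concentric simplex of half the size. Redefine $g$ so that it maps $\sigma^\circ$ affinely onto the concentric simplex $2g(\sigma)$, with four times the old derivative. Let it map the collar $\sigma\setminus\sigma^\circ$ homeomorphically onto $2g(\sigma)\setminus g(\sigma)$, with the old values on $\partial\sigma$. The radial direction is reversed on the collar, so $g$ is positive there. Now $g$ is positive outside the pairwise disjoint simplices $\sigma^\circ$.

\subsubsection*{Step 3: inserting sheets}
Fix $\sigma^\circ$, and let $\lambda$ be the core given by $(*)$ for a point of its collar. For $p\in\partial\sigma^\circ$, consider the $g$-image of the segment from the centre of $\sigma^\circ$ to $p$. Since $n\ge3$, general position provides a parallel copy of $\lambda$ in the thickened core, and an arc from the collar to this copy, whose $g$-images both miss that segment. We take the arc close to the path from $(*)$. We may assume that it avoids the stations, the tubes, the negative simplices, and the branch set of $g$.

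The same copy and arc work for all points near $p$. By compactness, we can divide $\sigma^\circ$ into finitely many \emph{sectors} $Z$, which are cones over small simplices of $\partial\sigma^\circ$, so that each sector has a tree $\lambda_Z$ and an arc $\gamma_Z$ whose images miss $g(Z)$. The image of the collar remains connected when $g(Z)$ is removed. Hence we can prolong $\gamma_Z$ backwards within the collar, so that it starts at an interior point of an $(n-2)$-face of $Z\cap\partial\sigma^\circ$, and its image meets $g(Z)$ only there.

By general position, we may assume that $g$ is injective on $\gamma_Z\cup\lambda_Z$, and that these sets are disjoint for different $Z$. Each core is used by boundedly many sectors. If $\delta$ is small, then by $(*)$ the set $g(Z\cup\gamma_Z)$ lies within distance $w_\lambda/4$ of $h(\lambda)$, away from its ends.

Widen each $\lambda_Z$ to a thin $(n-1)$-dimensional slit, which is a product near the ends of the core. Along the slit we insert a \emph{sheet}, as follows. If $h(\lambda)$ contains a branch point, the sheet is a copy of the part of $N$ over the thickened core. Otherwise, it is the product of $w_\lambda\Sigma$ with the interval of heights of the thickened core. In either case its front half is a subset of $\widetilde N$, on which we let $g$ be the inclusion. Cut $\R^n$ along the slit, cut the sheet along the image of the slit, and glue crosswise.

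The cut sheet is again a thickened tree. Hence the modified core is PL homeomorphic to the original one, by a homeomorphism which fixes the lateral boundary and is a product near the ends. On each end face, we have inserted a simple cover. For now we leave the end faces detached from the stations.

We also insert boundedly many further sheets, to make the fluxes match. In the core $\lambda$ of a copy of $\lambda(z)$, we make the number $k_\lambda$ of sheets positive, and such that $k_\lambda B^{a_\lambda}$ is divisible by $B^{a(e)}$ for all edges $e$ of $\lambda(z)$. Multiply all the original fluxes by a large constant. Then subtract $k_\lambda B^{a_\lambda}$ along each $\lambda(z)$, and give its copy this flux and the level $a_\lambda$. The fluxes remain positive and balanced. In the core of an original tripod, insert as many sheets as its remaining flux. This number is bounded by (N4).

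\subsubsection*{Step 4: cancelling the folds}
Fix a sector $Z$. We may assume that $\gamma_Z$ ends on the rim of its slit, where $g$ is now a two-fold winding map. Widen $\gamma_Z$ to a thin $(n-1)$-dimensional ribbon $A$, with one end disc on the $(n-2)$-face of $Z$ and the other on the rim. Then $g$ embeds $Z\cup A$. The sheet contains a copy $Z'\cup A'$ of the image, and $A$ meets $A'$ in the end disc on the rim. Thus
\[
 Y=Z\cup A\cup A'\cup Z'
\]
consists of two balls joined by a band.

Remove the interiors of $Z$ and $Z'$, and cut along the band. A regular neighbourhood of $Y$ is a ball, so up to homeomorphism this removes an open ball from the manifold. The two sides of the middle disc $A\cap A'$ form an equator of the new boundary sphere. One hemisphere consists of the slit sphere $\partial Z$ and the two sides of $A$. The other consists of $\partial Z'$ and the two sides of $A'$.

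Identify $\partial Z$ with $\partial Z'$ by means of $g$, and each side of $A$ with the opposite side of $A'$, the sides being compared in $\widetilde N$. These identifications agree at the ends of the band, because $g$ reverses orientation on $Z$, while it preserves orientation on $Z'$ and along the ribbons. They fix the equator, because around the middle disc each of the two angles of size $2\pi$ is bounded by opposite sides of $A$ and $A'$.

We have therefore glued the two hemispheres by a homeomorphism which fixes the equator. Such a gluing is conjugate to the standard reflection, and it closes the hole. So the manifold is unchanged, up to a PL homeomorphism supported near $Y$. The map $g$ descends to it, and $Z$ has disappeared.

We do this for all sectors, choosing disjoint end discs. The other sectors stay embedded at each stage, and the stations, the tubes and the end faces of the cores are unaffected. No negative simplices remain.

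\subsubsection*{Step 5: the map and its distortion}
We define a map $f_0$ into $N$. Outside the sheets, tubes and stations, let $f_0=\Pi\circ g$. On a sheet which is a part of $N$, let $f_0$ be the inclusion. On any other sheet, let
\[
 f_0(x,t)=\big(L^{a}\circ R_{w/(4\beta^{a})}(x/w),\,t\big),\qquad a=a_\lambda,\quad w=w_\lambda .
\]
This equals $\Pi\circ g$ for $x\in(w/4)I$, so it is compatible with all the gluings above. It restricts to a sheet load on each end face of a core.

On a tube, let $f_0(x,t)=(\phi_t(x),t)$, where $\phi_t$ is a packet load whose level and degree are the level and flux of the edge, and whose blocks are translated with the cross-section. The top and bottom of each station now carry loads. Their total degrees agree, since the flux is balanced. By Lemma \ref{lem:loads}, we can fill in the station with a map $(\phi_t(x),t)$ given by a tame family.

The identifications of the modified manifold with $\R^n$ are of finite type, and hence uniformly quasiconformal. We obtain a non-constant, locally Lipschitz map $f_0\colon\R^n\to N$ whose Jacobian is positive almost everywhere. At almost every point, either it has bounded distortion, or it has the form $(\phi_t(x),t)$ and
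\[
 Df_0=\begin{pmatrix}D\phi_t&0\\0&1\end{pmatrix}
 \begin{pmatrix}{\rm Id}&(D\phi_t)^{-1}\partial_t\phi_t\\0&1\end{pmatrix}.
\]
The second factor and its inverse have norm $\lessapprox1$.

Now stretch all the cylinders of $N$ by the factor $\nu$, and map the result $C(n)$-quasiconformally onto a sphere with $q$ punctures. Let $f$ be the composition of $f_0$ with these maps. Over the spheres with three holes, $f$ has bounded distortion. Elsewhere, up to a common factor and errors $\lessapprox1$, the singular values of $Df$ are $(\xi,\dots,\xi,\nu)$ with $1\le\xi\le\kappa^{1/m}$. For such a matrix,
\[
 K_O=\max\big((\nu/\xi)^m,\xi/\nu\big),\qquad K_I=\max\big(\nu/\xi,(\xi/\nu)^m\big).
\]
This completes the proof. \qed

\section{Conductors}\label{sec:conductors}

We next obtain networks from cruder data, in which mass may travel a long way in one step. A set is \emph{coarsely connected} if any two of its points are joined by a chain in the set with steps of bounded $d$-length. Fix $\Theta\ge2$.

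\begin{defn}\label{def:layers}
A \emph{layered system of depth $\ell$ with $q$ ends} consists of a size function, a simplicial tree $\cT$, and a set of \emph{nodes}. The tree has $q$ ends, its vertices have degree two or three, and it is rooted at a trivalent vertex. Its vertices are called \emph{stages}. Each node has a position in $\R^n$, a stage, and a mass. We require the following.
\begin{enumerate}[label=(L\arabic*)]
\item Each stage $t$ carries integers $a(t)\ge0$ and $0\le\ell(t)\le\ell$, with $(2\Theta)^{\ell(t)}\lesssim\beta^{a(t)}$. They vanish at trivalent stages, and change by bounded amounts along edges.
\item Every point of $\R^n$ is at bounded distance from a node, and unit balls contain boundedly many nodes. Nodes within distance $D$ have stages within distance $C(D)$ in $\cT$.
\item The mass of a node of stage $t$ is a multiple of $B^{a(t)}$, and is at least $2^{\ell(t)}B^{a(t)}$.
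\item For each edge $tt'$ of $\cT$, with $t'$ nearer to the root, the nodes of these two stages are partitioned into \emph{rooms} $U\cup U'$. The parts $U$ and $U'$, of stages $t$ and $t'$, are coarsely connected. They have the same total mass, which is $\lesssim(2\Theta)^{\ell(t)}B^{a(t)}$. Every node of $U$ is at bounded distance from a node of $U'$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:conductor}
A layered system of depth $\ell$ with $q$ ends gives a $\kappa$-network over a tree with $q$ ends, where $\kappa=(2\Theta)^{n\ell}$.
\end{prop}

\begin{proof}
Let $T$ be $\cT$, with the edge $tt'$ in (L4) given length $6W$, where $W=\beta^{a(t)}$. A node of stage $t$ becomes a vertex of height $t$ and scale $\beta^{a(t)}$. We add further vertices for each room.

\emph{The graph.} By (L3) and (L4), a room has $\lesssim\Theta^{\ell(t)}$ nodes. By walking around spanning trees, list the nodes of $U$ as $z_1,\dots,z_r$ and those of $U'$ as $z_{r+1},\dots,z_{r'}$. We can do this so that each node occurs boundedly often, and consecutive terms are at bounded distance. Choose $p=\ell(t)+C$ with $r'\le\Theta^p$, and put $\theta=1/(2\Theta)$. Identify the edge of $T$ with $[0,6W]$, with $t$ at $6W$, and set
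\[
 H(x)=4W-W\Theta^{-p}x,\qquad 0\le x\le r'.
\]

Let $J\subset[0,r']$ be a dyadic interval of length $2^{-i}$, where $0\le i\le p$, and let $x_J$ be its left end. We add a vertex $z_J$ of \emph{generation} $i$, with
\[
 w(z_J)=\theta^iW,\qquad h(z_J)=H(x_J)\pm\theta^iW .
\]
The sign is $+$ if $J\subset[0,r]$, and then $z_J$ is called \emph{incoming}. Otherwise the sign is $-$, and $z_J$ is \emph{outgoing}. For $i=p$, we also add an \emph{axis vertex} $c_J$, of height $H(x_J)$ and scale $\theta^pW$. The edges join:
\begin{itemize}
\item $z_j$ to $z_{[j-1,j]}$;
\item $z_J$ to the vertices of the two halves of $J$, or to $c_J$ if $i=p$;
\item consecutive axis vertices;
\item the two vertices $z_J$ of each generation whose intervals meet at $r$ (\emph{cross edges});
\item each node of $U$ to a nearby node of $U'$ (\emph{bypass edges}).
\end{itemize}
The function $H$ changes by at most $\theta^iW$ over an interval of length $2^{-i}$, with equality for $i=p$. Hence the height changes by $\gtrsim w$ along each edge. It decreases from $U$ to the axis, along the axis, and from the axis to $U'$. It also decreases along the cross and bypass edges.

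\emph{The flux.} Give all these edges the level $a=\min(a(t),a(t'))$, and call $B^a$ a unit. Multiply all masses in the system by a large constant. Send one unit through each bypass edge. For each cross edge, send one unit from $z_r$ to $z_{r+1}$ through it. By (L3), the remaining mass of each node can be divided among its intervals of generation $p$, with at least one unit for each. Send these amounts from $U$ to the axis, along the axis, and out to $U'$. Every edge now has positive flux, and (N3) holds. Moreover,
\[
 \mu(e)\lesssim(2\Theta)^{\ell(t)}W^m\lesssim(2\Theta)^{n\ell}(\theta^pW)^m .
\]
Together with (L1), this gives (N4) and the second part of (N2).

\emph{The positions.} For each room, choose a PL arc $\gamma\colon[0,r']\to\R^n$ such that $\gamma([j-1,j])$ has bounded length and is near $z_j$. Since $n\ge3$, we can make the arcs disjoint from each other and uniformly away from the nodes, with the whole family of finite type. Replace $\rho$ by the size function
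\[
 \rho'(x)=\min\Big(\rho(x),\ \inf_\gamma\inf_{y\in\gamma}\big(|x-y|+2^{-p(\gamma)}\rho(y)\big)\Big).
\]
Place $c_J$ at $\gamma(x_J)$. Place $z_J$ at a point whose Euclidean distances from $\gamma(x_J)$ and from the union of the arcs are comparable to $2^{-i}\rho$. Then (N1) holds for the new metric $d'$.

Suppose that two vertices are within $d'$-distance $D$, and count nodes as having generation $0$. Then either both generations are at most $C(D)$, or the vertices belong to the same arc, their generations differ by at most $C(D)$, and their points $x_J$ differ by at most $C(D)2^{-i}$. With (L2), this gives the first part of (N2).

\emph{The descent condition.} Fix $D$. In this paragraph, bounds may depend on $D$. At a node, (N5) follows from (L2) by descending along bypass edges. The same holds at any vertex from which a node is reached by a monotone path of bounded length.

From an axis vertex or an outgoing vertex, descend towards $U'$. The scale does not decrease before a node is reached. So in boundedly many steps we either reach a node, or descend by any prescribed multiple of the initial scale. By (N2), this suffices.

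Finally, let $z_J$ be incoming, of generation $i$, and let $k$ be large in terms of $D$. If $i\le k$, ascend to a node. If $p-i\le k$, descend to the axis. If $\dist(J,r)\le k2^{-i}$, ascend to an interval ending at $r$, and take its cross edge. In these cases we continue as above. In the remaining case, all vertices within distance $D$ are incoming vertices of the same arc. Their heights are at least
\[
 H(x_J)-C(D)\Theta^{i-p}\theta^iW+\theta^{i+C(D)}W\ge H(x_J)+\tfrac12\theta^{i+C(D)}W .
\]
We get below this height by passing to left halves boundedly many times.
\end{proof}

\section{Lakes of Wada}\label{sec:wada}

Let $\Lambda$ be a multiple of $40$ which is sufficiently large in terms of $n$, and put $\Theta=4^n\Lambda$. Choose the odd integer $\beta$ so that
\[
 5^{-n}\Lambda^n\le\Lambda^n-B\le4^{-n}\Lambda^n .
\]
The goal of this section is the following result.

\begin{prop}\label{prop:wada}
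For every $\ell\ge1$, there is a layered system of depth $\ell$ with $q=(\Lambda/4)^{m\ell}+3$ ends, whose constants depend only on $n$ and $\Lambda$.
\end{prop}

In this section, $\dist$ refers to the maximum norm. A \emph{$k$-cube} is a cube $\Lambda^k(v+[0,1]^n)$ with $v\in\Z^n$. Its \emph{children} are the $(k-1)$-cubes in it. Each child is described by $n$ \emph{digits} in $\{0,\dots,\Lambda-1\}$, which are the base $\Lambda$ digits of its lower corner in position $k-1$. Two $k$-cubes \emph{touch} if they intersect, and are \emph{adjacent} if they share an $(n-1)$-face. Chains and connectedness of families of cubes refer to adjacency.

\subsection{One step of the construction}\label{sec:step}
A \emph{state of order $k$} has, for each colour $i$, a \emph{lake} $E^i_k$ and a family $S^i_k$ of $k$-cubes. The lakes are unions of $k$-cubes, and are at least $5\Lambda^k$ apart. The $k$-cubes not in a lake are \emph{free}, and those touching no lake are \emph{clear}. The family $S_k^i$ consists of free cubes, and contains all those which touch $E_k^i$. No cube belongs to more than $2n+4$ families. A colour is \emph{dense} if its family contains all free cubes. Colour $0$ is always dense.

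For $P\in S^i_k$, choose greedily a number $\vartheta(P,i)\in\{10,20,\dots,C(n)\}$ so that $\vartheta(P,i)\ne\vartheta(P',j)$ whenever $i\ne j$ and $\dist(P,P')\le3\Lambda^k$. The child of $P$ with all digits $\vartheta(P,i)$ is its \emph{$i$-junction}. We obtain $E^i_{k-1}$ by adding the following $(k-1)$-cubes to $E^i_k$.
\begin{itemize}
\item The \emph{coat}: all children of free cubes which touch $E_k^i$.
\item The \emph{wires}: the $i$-junctions; for adjacent $P,P'\in S^i_k$, a chain between their junctions which changes each coordinate in turn; and a straight chain from the junction of $P$ to each $(n-1)$-face of $P$ lying in $E_k^i$.
\item For $i=0$ only, a \emph{filler} in each free cube. This is an initial segment, in lexicographic order, of the children with all digits in $[\Lambda/4,\Lambda/2)$. It is joined to the junction by one more wire, which changes each digit in turn to $\Lambda/4$.
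\end{itemize}
Coats and wires use at most $C(n)\Lambda^{n-1}$ children of a cube. We can thus choose the fillers so that \emph{every free cube has exactly $B$ free children}.

Let $i\neq0$ and $P\in S_k^i$. Let $\Xi_i(P)$ consist of the numbers $\vartheta(P',i)$, where $P'\in S^i_k$ is equal or adjacent to $P$, together with $0$ and $\Lambda-1$ if $P$ touches $E^i_k$. An \emph{$i$-heir} of $P$ is a free child with at least one digit within $1$ of $\Xi_i(P)$.

\begin{lem}\label{lem:step}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The new lakes are at least $5\Lambda^{k-1}$ apart. For $i\ne0$, each free cube touching $E^i_{k-1}$ is an $i$-heir. A cube is an heir for at most $n$ colours.
\item The free children of a free cube are connected, and adjacent free cubes have adjacent free children. The same holds for the $i$-heirs of cubes in $S^i_k$. Some free child of $P\in S_k^i$, which is an heir if $i\ne0$, is adjacent to the $i$-wires of $P$.
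\item Each child of $P$ added to lake $i$ is joined to the $i$-junction of $P$ by a bounded chain of cubes added to lake $i$ in the same step.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $n\ge3$, for any two straight pieces of wire there is a coordinate which is constant on both. For nearby wires of different colours, the corresponding digits are different multiples of $10$. Also, an $i$-wire stays $10\Lambda^{k-1}$ away from $E^j_k$ for $j\ne i$. This gives the separation. The second claim follows from the definition of $\Xi_i(P)$. The third holds because each digit is within $1$ of at most one of the sets $\Xi_i(P)$.

(ii) The wires consist of complete edges of the grid of multiples of $10$, ending at a face only where they meet a lake. Start from a free child. Change its digits $0$ to $1$ and $\Lambda-1$ to $\Lambda-2$, and then increase by one each digit divisible by $10$. These steps keep it free, and keep an heir an heir. If it lies in the box reserved for the filler, increase a digit until it has left the box and that digit is not divisible by $10$.

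Now some digit lies outside $[\Lambda/4,\Lambda/2)$. For an heir, we take the digit near $\Xi_i(P)$. Keeping this digit until last, change all digits in turn to $\vartheta(P,i)+1$, with $i=0$ in the case of free children. At most one digit is divisible by $10$ at any time, so no wire is met. From the cube reached, we can go straight into any adjacent cube of $S^i_k$. For the last claim, increase one or two digits of the junction by one.

(iii) Only cubes of the coat need an argument. Such a cube touches $E^i_k$ at some point $x$. Among the $k$-cubes containing $x$, take a chain from $P$ to the lake, and stop at the last free cube before it first enters the lake. These free cubes belong to $S^i_k$, and their children at $x$ belong to the coat. The last one has a coated face, which is joined by a wire to its junction. From there we follow the wires back to $P$.
\end{proof}

\subsection{Streets}
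Let $\cO$ be the set of the $\Lambda/4$ digits in $[5\Lambda/8,7\Lambda/8)$. Identify $\cO^\ell$ with a cyclic group. Index the $n$-tuples of words with sum zero as $(\omega_{i,1},\dots,\omega_{i,n})$, where $1\le i\le q-3$. Any $n-1$ of the words determine $i$. We use these $q-3$ colours, and three colours $0,-1,-2$ which are always dense. For $i\ge1$, put
\[
 k_i=i(\ell+10),\qquad \ell_i(k)=\min\big(\ell,(k-k_i-5)^+\big).
\]
Let $\omega_{i,c}(k)$ be the integer formed by the last $\ell_i(k)$ digits of $\omega_{i,c}$, and define
\begin{gather*}
 A^i_{k,c}=\bigcup_{j\ge k}\Lambda^j\big(\Lambda^{\ell_i(j)}\Z+\omega_{i,c}(j)\big),\\
 \Gamma^i_k=\{x\in\R^n: x_c\in A^i_{k,c}\text{ for at least $n-1$ indices }c\}.
\end{gather*}
The grids $\Gamma^i_k$ grow as $k$ decreases, and $\Gamma_k^i$ meets every $(k+\ell_i(k))$-cube. Note that
\begin{equation}\label{eq:digits}
 \text{points of $A^i_{k,c}$ have digits in $\cO\cup\{0\}$ in all positions below $k+\ell_i(k)$.}
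\end{equation}
A \emph{street cube} of colour $i$ is a clear $k$-cube whose lower corner is in $\Gamma^i_k$.

If $\ell_i(k)>0$, we let $S^i_k$ consist of the $i$-heirs and the street cubes. If $\ell_i(k)=0$, colour $i$ is dense. At order $k_i$, we \emph{merge} colour $i$ into colour $0$: we add $E^i_{k_i}$ to lake $0$, and discard colour $i$.

These rules always produce a state. Indeed, at any order, at most one remaining colour $i\ge1$ has $\ell_i(k)<\ell$. For the others, a point of $A^i_{k,c}$ determines $\omega_{i,c}$, since $0\notin\cO$. So a cube is a street cube for at most $n$ of them. By Lemma \ref{lem:step}(i), it belongs to at most $2n+4$ families.

Start with empty lakes at a large order, and run the construction down to order $0$. Let the starting order tend to infinity, and pass to a diagonal subsequence. As the rules are local, we get states of all orders $k\ge0$ which obey them. We call this the \emph{main process}. The cubes with a vertex at the origin stay clear, so every point lies in a free cube of some order.

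\begin{lem}\label{lem:connected}
Let $i\ge1$ and $k>k_i$, and let $Q$ be a free cube of order greater than $k+\ell_i(k)$. Then the cubes of $S^i_k$ in $Q$ form a non-empty connected family.
\end{lem}

\begin{proof}
By Lemma \ref{lem:step}(ii), we may assume that $\ell_i(k)>0$. Put $k'=k+\ell_i(k)$ and $r=\Lambda^k+\dots+\Lambda^{k'-1}$.

A cube which touches a wire or filler cube of its own order has at least $n-1$ digits in $[9,\Lambda/2]$. It therefore cannot have $n-1$ digits in $\cO\cup\{0\}$. All the later coats around a wire or filler cube stay inside the cubes touching it. By \eqref{eq:digits}, a $k$-cube with lower corner in $\Gamma^i_k$ is thus clear exactly when its distance from the lakes of order $k'$ exceeds $r$.

In a free $k'$-cube, call the $k$-cube with offsets $\Lambda^k\omega_{i,c}(k)$ the \emph{hub}. It is more than $r$ away from the boundary. Any street cube in this $k'$-cube can be moved to the hub through street cubes, by changing first its exceptional coordinate and then the others. Hubs of adjacent free $k'$-cubes are joined by a straight chain of street cubes. By Lemma \ref{lem:step}(ii), the street cubes of order $k$ in $Q$ are therefore connected.

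Every other cube of $S^i_k$ in $Q$ is an iterated heir of a cube $P$, where either $P$ is a street cube in $Q$, or $P=Q$. The iterated heirs of $P$ of order $k$ are connected, so it suffices to connect one of them to a street cube.

If $P$ is a street cube, consider its child with digit $\vartheta(P,i)+1$ in the exceptional coordinate and $0$ in the others. It is both an heir and a street cube, and we iterate.

If $P=Q$, choose an iterated heir $Q'$ of order $k'$ which is adjacent to $E^i_{k'}$. Go from its hub straight towards the common face. The first cube which is not clear is free, and is at distance $r$ from $E^i_{k'}$. This cube and its ancestors in $Q'$ touch lake $i$ at their respective orders. By Lemma \ref{lem:step}(i), it is an iterated heir of $Q'$.
\end{proof}

\subsection{The merging regions and the tree of stages}
Let $G_i$ be the union of the $(k_i-1)$-cubes added to lake $0$ in the step right after colour $i$ is merged. Inside $G_i$ we run an \emph{auxiliary process} with three dense colours, from order $k_i-2$ down to order $0$, by the rules of Section \ref{sec:step}. Its initial lakes are $E^0_{k_i}$ and $E^i_{k_i}$, taken before merging, and the closure of $\R^n\setminus E^0_{k_i-1}$. They are at least $\Lambda^{k_i-1}$ apart, and the initial free cubes are exactly those in $G_i$. This does not affect the main process.

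The \emph{tiles} are the free $0$-cubes of all the processes, and the cubes added to a lake in any process, except for the $(k_i-1)$-cubes that make up the sets $G_i$. They tile $\R^n$. Because each lake receives a coat in each step, touching tiles have comparable sizes. Let $\rho$ be a size function comparable on each tile to its side length.

By Lemma \ref{lem:step}, the following pairs are at bounded $d$-distance, whenever they are tiles:
\begin{equation}\label{eq:near}
\begin{gathered}
 \text{a child of $P$ added to a lake, and the junction of $P$;}\\
 \text{the junctions of adjacent cubes of one family;}\\
 \text{the junctions of a cube and of one of its heirs.}
\end{gathered}
\end{equation}
Here the colour is fixed, and for a dense colour any free child may replace the heir.

The stages of a process are the pairs $(i,t)$, where $i$ is a colour present at order $t\ge1$, and one more stage of order $0$. Join consecutive stages of the same colour. Join the three stages of order $1$ to the stage of order $0$. For each $i\ge1$, delete the stages $(0,k_i)$ and $(i,k_i)$ of the main process. Then join
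\begin{equation}\label{eq:join}
 (0,k_i+1),\qquad (i,k_i+1),\qquad (0,k_i-1)
\end{equation}
to the stages of order $k_i-2$ of the three respective colours of the $i$th auxiliary process. The result is a tree $\cT$ with $q$ ends, whose trivalent vertices are the stages of order $0$. We root it at the stage of order $0$ of the main process.

For $i\ge1$, put $\ell(i,t)=\ell_i(t)$. At all other stages, put $\ell(\cdot)=0$. At a stage of order $t$ with $\ell(\cdot)=0$, we take one node for each free $t$-cube. It is placed at the centre of the junction of the relevant colour, or at the centre of the cube if $t=0$.

\subsection{The remaining nodes}
Fix $i\ge1$, and drop it from the notation. The families $S_t$ contain too many cubes to serve as nodes, since they cover the whole shore of the lake. We therefore use larger cubes away from the streets. Define
\[
 \sigma_t(x)=\min_{j\ge t}\,2^{t-j}\big(\Lambda^j+\dist(x,\Gamma_j)\big).
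\]
This function is $1$-Lipschitz and at least $\Lambda^t$. It satisfies
\begin{gather}
 \sigma_t=\min\big(\sigma_{t+1}/2,\ \Lambda^t+\dist(\cdot,\Gamma_t)\big),\label{eq:rec}\\
 \sigma_t\ge2^{-\ell(t)}\big(\Lambda^t+\dist(\cdot,\Gamma_t)\big).\label{eq:low}
\end{gather}
For \eqref{eq:low}, use $\Gamma_j\subset\Gamma_t$ when $j\le t+\ell(t)$, and $\dist(\cdot,\Gamma_t)\le\Lambda^{t+\ell(t)}$ when $j>t+\ell(t)$.

Call a $k$-cube \emph{$t$-small} if $\sigma_t\ge\Lambda^k$ on it. Let $\cW_t$ be the family of maximal $t$-small cubes. A $t$-small cube of order greater than $t$ misses $\Gamma_t$. Hence the cubes of $\cW_t$ have orders between $t$ and $t+\ell(t)$. On each of them, $\sigma_t$ is at most $2\Lambda$ times the side length, so touching cubes of $\cW_t$ differ in order by at most one.

The \emph{nodes of stage $(i,t)$} are the cubes of $\cW_t$ which belong to the family $S_k$ of their order. They are placed at the centres of their junctions. For $\ell(t)=0$, this agrees with the earlier definition. For $P\in S_k$, let $\tau(P)\le k$ be the least $t$ for which $P$ is $t$-small. If $\tau(P)<k$, then $\ell(\tau(P))>0$, so $(i,\tau(P))$ is a stage whenever $k>k_i$.

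\begin{lem}\label{lem:nodes}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The nodes of stage $t$ in a free cube of order greater than $t+\ell(t)$ form a non-empty coarsely connected set.
\item A cube of order $t+\ell(t)+1$ contains $\lesssim\Theta^{\ell(t)}$ nodes of stage $t$.
\item Let $t>k_i$. Suppose that $P\in S_k$ is a node of stage $t+1$, or that $\tau(P)=t+1$. Then the junction of $P$ is at bounded distance from a node of stage $t$ contained in $P$.
\item The values of $\tau$ on touching cubes of comparable size differ by a bounded amount. A node $P$ of stage $t$ has $|\tau(P)-t|\lesssim1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $Y\in S_t$, let $W(Y)\in\cW_t$ be the cube containing $Y$. If $W(Y)\ne Y$, then $W(Y)$ misses $\Gamma_t$, so it contains no street cube of order at least $t$. Then $Y$ is an iterated heir of $W(Y)$. Thus $W(Y)$ is always a node, and every node arises in this way.

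Let $Y,Y'\in S_t$ be adjacent, with $W(Y)\ne W(Y')$. Then these two nodes are adjacent, or one is adjacent to an heir of the other. The claim follows from \eqref{eq:near} and Lemma \ref{lem:connected}.

(ii) Let $Q$ be the cube. An interval of length $\Lambda^{t+\ell(t)}$ contains at most $\ell(t)+2$ points of $A_{t,c}$. Hence $\lesssim(\ell(t)+1)^m$ lines of $\Gamma_t$ pass near $Q$. By \eqref{eq:low}, the number of cubes of $\cW_t$ in $Q$ is at most a constant times
\[
 \int_Q\sigma_t^{-n}\le2^{n\ell(t)}\int_Q\big(\Lambda^t+\dist(x,\Gamma_t)\big)^{-n}dx
 \lesssim2^{n\ell(t)}(\ell(t)+1)^m\Lambda^{\ell(t)}.
\]
This is at most $\Theta^{\ell(t)}$.

(iii) In both cases, $P$ is $(t+1)$-small, its parent is not $t$-small, and $t<k\le t+\ell(t)+2$. Let $P_0=P$, and let $P_{j+1}$ be the heir of $P_j$ with all digits $\vartheta(P_j,i)+1$. If $k\le t+3$, then $P_{k-t}$ is $t$-small. Otherwise, \eqref{eq:digits} gives $\dist(P_3,\Gamma_t)\ge\Lambda^{k-3}$, and $P_3$ is $t$-small by \eqref{eq:rec}. So one of $P_0,\dots,P_3$ is a node of stage $t$, and \eqref{eq:near} applies.

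(iv) Suppose that $P$ is not $t$-small. On any touching cube of comparable size, $\sigma_t$ is then at most a constant times the side length. By \eqref{eq:rec}, that cube is not $(t-C)$-small. This proves the first claim. For the second, apply the same observation to the parent of the node.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wada}]
At a stage of order $t$ with $\ell(\cdot)=j$, let $a(\cdot)$ be the largest integer $a$ with
\[
 B^a(2\Theta)^j\le B^{t+j}.
\]
Thus $a=t$ when $j=0$. We have $t\ge j$, and $B^2\ge(2\Theta)^n$ for large $\Lambda$. Hence $B^{a+1}\ge(2\Theta)^{mj}$, and (L1) follows.

To check (L2), give each tile a stage. A free $0$-cube gets the stage of order $0$ of its process. A child of a $k$-cube $P$ added to lake $i$ gets the stage $(i,\tau(P))$ if $i\ge1$ is a colour of the main process, and $(i,k)$ otherwise. Different lakes never touch. So by Lemma \ref{lem:nodes}(iv) and \eqref{eq:join}, touching tiles have stages at bounded distance in $\cT$.

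By the same part of the lemma, each node has a stage at bounded distance from that of its tile. In particular, a tile contains boundedly many nodes. By \eqref{eq:near} and Lemma \ref{lem:nodes}(iii), each tile is at bounded distance from a node. This proves (L2).

We now assign the masses. Let $C_0$ be a large integer. In the main process, give each free $k$-cube the weight $C_0B^k$. This is the total weight of its free children. A free $k_i$-cube contains at least one, and at most $4^{-n}\Lambda^{2n}\le B^2$, initial free cubes of the $i$th auxiliary process. Divide its weight among them in positive multiples of $C_0B^{k_i-2}$, and then divide equally among free children at each step. In every process, the weight of a free $t$-cube is now a positive bounded multiple of $B^t$.

At a stage with $\ell(\cdot)=0$, the mass of a node is the weight of its cube. At any other stage $(i,t)$, divide the weight of each free cube of order $t+\ell_i(t)+1$ among the nodes in it. This weight is comparable to $C_0(2\Theta)^{\ell_i(t)}B^{a(i,t)}$. By Lemma \ref{lem:nodes}(ii), if $C_0$ is large, the division can be made so that (L3) holds.

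It remains to define the rooms. For an edge between stages of orders $t$ and $t-1$ in one process, a room consists of the nodes of these stages in one free cube. The order of this cube is $t+\ell(i,t)+1$ if $\ell(i,t)>0$, and $t$ otherwise. The two total masses both equal the weight of the cube. In the first case, (L4) follows from Lemma \ref{lem:nodes}(i) and (iii). In the second case, the room has bounded diameter, so (L4) holds whichever stage is nearer to the root.

For the three edges in \eqref{eq:join}, a room consists of the nodes in one free $(k_i+1)$-cube $Q$ of the main process. Again the total masses agree, and we claim that the room has bounded diameter. By Lemma \ref{lem:step}(ii) and (iii), the initial auxiliary cubes in $Q$ are joined by bounded chains in $G_i$. So their junctions of any one colour are at bounded distance from each other. By Lemma \ref{lem:step}(ii), one of these cubes shares a face with the $0$-wires of $Q$, one with the $i$-wires of $Q$, and one with a free $(k_i-1)$-cube of the main process in $Q$. The auxiliary wires running to these faces, together with \eqref{eq:near}, give paths of bounded length to the nodes of the three stages in \eqref{eq:join}. This proves the claim, and (L4) follows.
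\end{proof}

\section{Proofs of the main results}\label{sec:final}

We restate the main theorem before completing its proof.

\begin{mainthm}
Let $n\ge3$ and $\eps>0$. If $K_1$ and $K_2$ satisfy \eqref{eq:compatible}, then
\[
 c(n,\eps)\,(K_1K_2)^{\frac{n-1}{n}-\eps}\le q(n;K_1,K_2)\le C(n)\,(K_1K_2)^{\frac{n-1}{n}},
\]
where $c(n,\eps)>0$.
\end{mainthm}

\begin{proof}
The upper bound is Proposition \ref{prop:upper}. For the lower bound, we may assume that $\eps<1/2$. The conformal embedding $\R^n\to\S^n$ omits a point, so we may also assume that $K_1K_2$ is large in terms of $n$ and $\eps$. Put $\delta=\eps/2$, and fix $\Lambda$ so large that $\Lambda/4\ge(2\Theta)^{1-\delta}$, where $\Theta=4^n\Lambda$. Let $\ell$ be the largest integer with
\[
 \kappa:=(2\Theta)^{n\ell}\le(K_1K_2)^{1-\delta}.
\]
Propositions \ref{prop:wada} and \ref{prop:conductor} give a $\kappa$-network over a tree with $q$ ends, where
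\[
 q\ge(\Lambda/4)^{m\ell}\ge\kappa^{(1-\delta)m/n}\ge c(n,\eps)(K_1K_2)^{m/n-\eps}.
\]
Apply Proposition \ref{prop:realize} with $\nu=K_1^{(1-\delta)/m}$. The resulting map $f$ omits $q$ points. By \eqref{eq:compatible},
\begin{align*}
 K_O(f)&\lessapprox\max\big(K_1,K_2^{1/m}\big)^{1-\delta}=K_1^{1-\delta},\\
 K_I(f)&\lessapprox\max\big(K_1^{1/m},K_2\big)^{1-\delta}=K_2^{1-\delta}.
\end{align*}
Also by \eqref{eq:compatible}, $\log\kappa\le n\min(\log K_1,\log K_2)$. Hence $K_O(f)\le K_1$ and $K_I(f)\le K_2$ once $K_1K_2$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The three conditions correspond to $(K_1,K_2)=(K,K^{n-1})$, $(K^{n-1},K)$ and $(K,K)$. Apply Theorem \ref{thm:main}, and let $\eps\to0$.
\end{proof}

\begin{rem}
Any two subsets of $\S^n$ with $q$ points are related by a diffeomorphism. Our construction therefore shows, independently of \cite{Ri85,DP}, that for $n\ge3$ every finite subset of $\S^n$ is omitted by some non-constant entire quasiregular map.
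\end{rem}

\begin{rem}\label{rem:values}
Place one of the omitted points of our examples at infinity. We obtain $K$-quasiregular maps $f\colon\R^n\to\R^n$ which, for large $K$, omit at least $c(n,\eps)K^{n-1-\eps}$ points. Each of these is a $(K,0)$-quasiregular value in the sense of \cite{KO,KZ}. It lies in $\partial f(\R^n)$, since the omitted set is finite. In particular, $f$ has no limit at infinity. Hence neither the Little Picard theorem of \cite{KO} nor the Great Picard theorem of \cite{KZ} can hold with a constant $O(K^\alpha)$ for $\alpha<n-1$.
\end{rem}

\end{document}
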